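\documentclass[a4paper,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\lgrt}{\mathfrak{lgrt}}
\newcommand{\ls}{\mathfrak{ls}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bt}{\bar{\mathfrak{t}}}
\newcommand{\GC}{\mathsf{GC}_2}
\newcommand{\icg}{\mathsf{ICG}}
\newcommand{\graphs}{\mathsf{graphs}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sN}{\mathsf{N}}
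\newcommand{\sU}{\mathsf{U}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Graph complexes and the Grothendieck-Teichm\"uller Lie algebra in higher depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove M. Felder's conjecture that T. Willwacher's isomorphism $H^0(\GC)\cong\grt$ matches the filtration by maximal valence with the depth filtration, in every depth. For every $p$, we identify the degree one cohomology of the $p$-loop part of $\icg(1)$ with the solutions of a linearized pentagon equation, and we embed $\mf^p\grt/\mf^{p+1}\grt$ into it.

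This embedding is shown to be bijective for $p\leq 4$. The case $p=4$ proves the motivic Broadhurst-Kreimer conjecture in depth four. Bijectivity for $p\geq5$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

V. Drinfeld's Lie algebra $\grt$ \cite{D} consists of Lie series in two letters $x,y$. It is graded by weight, the number of letters, and filtered by depth, the least number of letters $y$. By work of F. Brown \cite{B0} and the recent proof of the Deligne-Drinfeld conjecture \cite{O,W2}, it is free on generators $\sigma_3,\sigma_5,\dots$ of depth one. Freeness does not determine the depth filtration, and we shall not use it.

T. Willwacher \cite{W1} constructed an isomorphism $\omega:H^0(\GC)\to\grt$, where $\GC$ is M. Kontsevich's graph complex. M. Felder \cite{F} filtered $\GC$ by the number of vertices minus the maximal valence. He also considered the degree one cohomology $E_1^{p,1-p}(1)$ of the $p$-loop part of the complex $\icg(1)$ of internally connected graphs. He obtained isomorphisms
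\begin{equation}\label{conj}
\gr^pH^0(\GC)\overset{\omega}{\cong}\gr^p\grt\cong E_1^{p,1-p}(1)
\end{equation}
for $p=2$, and conjectured them for all $p$. We prove the first one in full.

\begin{thmA}
For every $p\geq1$, we have $\omega(\mf^pH^0(\GC))=\mf^p\grt$.
\end{thmA}

Next, let $\lgrt^p$ be the space of solutions of depth $p$ of the linearized pentagon equation (Definition \ref{def:lp}), and let $\ls^p$ be the depth $p$ part of the linearized double shuffle Lie algebra.

\begin{thmB}
For every $p\geq1$, the $p$-loop part of $\icg(1)$ has no cohomology in degrees $\leq0$, and
\[
\gr^p\grt\ \subset\ \lgrt^p\cong E_1^{p,1-p}(1),\qquad \lgrt^p\subset\ls^p .
\]
Up to normalization, the resulting injection $\gr^pH^0(\GC)\to E_1^{p,1-p}(1)$ marks a vertex of maximal valence as external.
\end{thmB}

It is conjectured that $\gr^p\grt=\ls^p$, see \cite{B1}. A. Goncharov proved this for $p\leq3$ \cite{G2}, and F. Naef and T. Willwacher checked it by computer in weights $\leq 29$ \cite{NW}. Depth four is the first in which $\ls$ has generators attached to cusp forms. F. Brown constructed elements of $\ls^4$ from period polynomials and conjectured that they lift \cite{B1}. We settle this depth.

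\begin{thmC}
In every weight, $\gr^4\grt=\lgrt^4=\ls^4$. Hence \eqref{conj} holds for all $p\leq4$.
\end{thmC}

The proof only uses the subalgebra generated by the $\sigma_i$. It therefore shows that F. Brown's elements are motivic, and it gives the dimensions predicted by D. Broadhurst and D. Kreimer \cite{BK} in depth four (Corollary \ref{cor:BK}).

We do not prove that $\gr^p\grt\to E_1^{p,1-p}(1)$ is onto for $p\geq5$. By Theorem B, this is equivalent to the statement that every element of $\lgrt^p$ is the leading term of an element of $\grt$. It holds in weights $w\not\equiv p\bmod 2$, where both sides vanish, and by \cite{NW} in weights $w\le 29$.

The proofs of Theorems A and B adapt arguments of P. \v Severa and T. Willwacher \cite{SW,W1} to graphs in which one external vertex is never split. The upper bound in Theorem C follows A. Goncharov's comparison of modular and Voronoi complexes \cite{G1,G3}, and uses a computation of I. Horozov \cite{H}. The main new step is the lower bound. We evaluate an Eisenstein cocycle of $\GL_4(\Z)$ on the depth four terms of the quadratic relations among the $\sigma_i$, and we find the nonzero numbers $L(f,w-3)$ for the Hecke eigenforms $f$ of weight $w$. These depth four terms were studied by F. Brown \cite{B2}, and a link with critical $L$-values was conjectured by S. Yasuda (unpublished).

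We work over $\Q$ and one weight at a time, so completions play no role.

\section{The Grothendieck-Teichm\"uller Lie algebra and its linearizations}

\subsection{Definitions}
The Lie algebra $\mathfrak t_{n+1}$ has generators $t_{ij}=t_{ji}$ for $0\le i\ne j\le n$, and relations $[t_{ij},t_{kl}]=[t_{ij}+t_{ik},t_{jk}]=0$ for distinct indices. A Lie polynomial $\psi$ lies in $\grt$ if, with $z=-x-y$,
\begin{gather*}
\psi(x,y)+\psi(y,x)=0,\qquad \psi(x,y)+\psi(y,z)+\psi(z,x)=0,\\
\psi(t_{01},t_{12}+t_{13})+\psi(t_{02}+t_{12},t_{23})=\psi(t_{12},t_{23})+\psi(t_{01}+t_{02},t_{13}+t_{23})+\psi(t_{01},t_{12}).
\end{gather*}
We write $\bar\psi$ for the part of $\psi$ with the fewest letters $y$, and identify $\gr^p\grt$ with a space of such leading terms. For odd $i\geq3$, we fix any $\sigma_i\in\grt$ of weight $i$ with $\bar\sigma_i=\ad_x^{i-1}y$.

\begin{lemma}\label{lem:half}
If $0\neq\psi\in\grt$ has weight $w$ and depth $p$, then $2p<w$.
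\end{lemma}
\begin{proof}
Antisymmetry gives $2p\leq w$, with equality only if $\psi$ is homogeneous of bidegree $(p,p)$. In that case, the part of bidegree $(p,p)$ of the hexagon equation reads $(1-2(-1)^p)\psi=0$.
\end{proof}

We encode the word $x^{a_0}y\cdots yx^{a_p}$ by $v_0^{a_0}\cdots v_p^{a_p}$. A Lie polynomial with $p\ge1$ letters $y$ then gives a translation invariant polynomial, which we write in two ways:
\[
F(v_0:\dots:v_p)=F(u_1,\dots,u_p),\qquad u_i=v_i-v_{i-1}\quad(i\in\Z/(p+1)).
\]
The symbol $\sum_\cyc$ denotes the sum over the cyclic shifts of $(u_0,\dots,u_p)$. A function is \emph{alternal} in $a_1,\dots,a_p$ if, for $0<j<p$, its values on the shuffles of $(a_1,\dots,a_j)$ with $(a_{j+1},\dots,a_p)$ add up to zero. Lie polynomials correspond to those $F$ which are alternal in $u_1,\dots,u_p$.

\begin{definition}
For $p\geq2$, let $\ls^p$ be the space of polynomials $F$ which are alternal both in $u_1,\dots,u_p$ and in $v_1,\dots,v_p$. Put $\epsilon_i=u_1^{i-1}$ for odd $i$, and let $\ls^1$ be spanned by $\epsilon_3,\epsilon_5,\dots$.

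Let $\fk^p$ be the space of polynomials $F$ which are even, cyclically invariant and alternal in $u_1,\dots,u_p$, and which for $p\geq2$ satisfy
\begin{equation}\label{circ}
\sum_{j=1}^pF(v_0:v_j:\dots:v_p:v_1:\dots:v_{j-1})=0 .
\end{equation}
\end{definition}

Thus $\fk$ is the even part of the linearized Kashiwara-Vergne Lie algebra \cite{RS}, with $\epsilon_1=1$ added. For functions of depths $p$ and $q$, possibly rational, we use the bracket
\begin{equation}\label{bracket}
\{F,F'\}=\sum_\cyc\big(F(u_1,\dots,u_p)F'(u_{p+1},\dots,u_{p+q})-F'(u_1,\dots,u_q)F(u_{q+1},\dots,u_{p+q})\big).
\end{equation}
The element $\epsilon_1$ is central.

\begin{theorem}[\cite{G1,G2}, see also \cite{B1,RS}]\label{thm:known}
We have $\ls^p\subset\fk^p$ for all $p$. For $p=2,3$, we have $\fk^p=\ls^p=\gr^p\grt$, and this space is spanned by iterated brackets of the $\epsilon_i$.
\end{theorem}

\subsection{The linearized pentagon equation}
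Let $\bt_n$ be generated by $x_i$ and $t_{ij}$, for $1\leq i\ne j\leq n$, with the above relations among the $t_{ij}$ and
\[
[x_i,x_j]=[x_k,t_{ij}]=[x_i+x_j,t_{ij}]=0\qquad(i,j,k\text{ distinct}).
\]
These are the terms of highest degree in $x_i=t_{0i}$ of the relations of $\mathfrak t_{n+1}$.

\begin{definition}\label{def:lp}
The space $\lgrt^p$ consists of the Lie polynomials $\phi$ of weight $\geq2$, of degree $p$ in $y$ and even in $x$, such that in $\bt_3$
\begin{equation}\label{LP}
\phi(x_1,t_{12}+t_{13})+\phi(x_2,t_{23})=\phi(x_1+x_2,t_{13}+t_{23})+\phi(x_1,t_{12}).
\end{equation}
\end{definition}

The next result is a linearized analogue of H. Furusho's theorem \cite{Fu}. The module in its proof is modeled on the differential equations of the two-variable polylogarithms used there.

\begin{proposition}\label{prop:ls}
We have $\lgrt^p\subset\ls^p$.
\end{proposition}
\begin{proof}
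Let $p\geq2$. Take the free $\Q[v_n:n\in\Z]$-module on symbols $[S;i,j]$, where $S\subset\Z$ is cofinite and $i,j\in S$. Let $i^-$ and $i^+$ be the neighbours of $i$ in $S$. Let $x_1,x_2,x_3$ multiply $[S;i,j]$ by $v_i$, $v_j-v_i$, $-v_j$, and put
\begin{align*}
t_{12}[S;i,j]&=[S\setminus i;i^-,j]-[S\setminus i;i^+,j]&&(i\neq j),\\
t_{23}[S;i,j]&=[S\setminus j;i,j^-]-[S\setminus j;i,j^+]&&(i\neq j),\\
t_{13}[S;i,i]&=[S\setminus i;i^-,i^-]-[S\setminus i;i^+,i^+].
\end{align*}
In the remaining cases these operators act by zero. The relations involving the $x_i$ are clear. The operators $t_{12}(t_{13}+t_{23})$ and $(t_{13}+t_{23})t_{12}$ both vanish if $i=j$. They agree if $i\ne j$ are not neighbours, since the two moves are then independent. If $j=i^+$, both give $[S';j^+,j^+]-[S';i^-,j^+]$, where $S'=S\setminus\{i,j\}$. The case $j=i^-$ and the relation $[t_{23},t_{12}+t_{13}]=0$ follow by symmetry. So we have a $\bt_3$-module.

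Let $F$ be the polynomial of $\phi\in\lgrt^p$. Apply \eqref{LP} to $[\Z;i,j]$ with $1\leq i,j\leq p$, and take the coefficient of $[\Z\setminus\{1,\dots,p\};0,0]$. The terms $\phi(x_2,t_{23})$ and $\phi(x_1,t_{12})$ each leave one marker in place, so they do not contribute. Under $t_{12}+t_{13}$, the first marker erases a growing interval, and it carries the second marker along once they meet. Hence the first term contributes
\[
S_i=(-1)^{p-i}\sum_{\mathbf v}F(v_0:\mathbf v:v_i),
\]
where $\mathbf v$ runs over the shuffles of $(v_1,\dots,v_{i-1})$ with $(v_p,\dots,v_{i+1})$. Likewise the third term contributes $S_j$. Thus $S_i=S_p=F(v_0:\dots:v_p)$ for all $i$.

With permuted variables, these identities say that for noncommuting letters $X_1,\dots,X_p$,
\[
\sum_{\rho}F(v_0:v_{\rho1}:\dots:v_{\rho p})\,X_{\rho1}\cdots X_{\rho p}=\sum_{\rho p=p}F(v_0:v_{\rho1}:\dots:v_{\rho p})\,[X_{\rho1},[X_{\rho2},\dots,X_p]],
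\]
where $\rho$ runs over permutations. The left side is therefore a Lie polynomial, so $F$ is alternal in $v_1,\dots,v_p$.
\end{proof}

\subsection{The generators in depth three}\label{sec:trees}
We regard cyclic words as invariant functions of matrices of arbitrary size. We write $\partial_yT$ for the gradient with respect to a letter $y$. The Kirillov-Kostant bracket of $T$ and $T'$ is the sum of $\tr(y[\partial_yT,\partial_yT'])$ over all letters. A \emph{tree} is a combination of cyclic words $\tr(\alpha\beta)$ with Lie words $\alpha,\beta$. If $T(x,y)$ has $p+1$ letters $y$, its polynomial $F$ is defined as that of $\partial_yT$. It is cyclically invariant, and for $x=\mathrm{diag}(v_i)$,
\[
T=\frac1{p+1}\sum F(v_{i_0}:\dots:v_{i_p})\,y_{i_0i_1}\cdots y_{i_pi_0}.
\]
The \emph{divergence} of $T$ is the sum over all ways of replacing two cyclically adjacent letters by their product, where $x\cdot x=x$, $y\cdot y=y$ and $x\cdot y=y\cdot x=0$.

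We recall the following from \cite[Proposition 5.7]{D} and \cite[Theorem 4.1]{AT}. For $\psi\in\grt$ of weight $w$, there is a tree $T_\psi$ with $\partial_xT_\psi=\psi(z,x)$ and $\partial_yT_\psi=\psi(z,y)$. It is symmetric in $x,y,z$. Its divergence is a multiple of $\tr((x+y)^w-x^w-y^w)$. Up to a global sign, $\psi\mapsto T_\psi$ is a morphism of Lie algebras.

The next proposition is a form of the passage to genus one used in \cite{B2,S}. We prove the formulas that we need.

\begin{proposition}\label{prop:xi}
There is a linear map $\psi\mapsto\sum_p\xi^p_\psi$ from $\grt$ to rational functions which are even, cyclically invariant and alternal in $u_1,\dots,u_p$, with the following properties.
\begin{enumerate}
\item Up to a global sign, it takes the bracket of $\grt$ to \eqref{bracket}.
\item Its first nonzero component is $\bar\psi$, and $\xi_\psi^p=0$ unless $p\equiv w\bmod2$.
\item The function $\xi_i:=\xi^3_{\sigma_i}$ differs by a polynomial from $R_i/12$, where
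\[
R_i=\sum_\cyc\Big(\frac1{u_1}-\frac1{u_2}\Big)\frac{\epsilon_i(u_3)-\epsilon_i(u_0)}{u_1+u_2}.
\]
\item For $F=\xi_i$, the left side of \eqref{circ} is $0$ if $i\geq5$, and $-1$ if $i=3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $T_\psi=\sum T_p$ in the letters $X=x+y/2$ and $y$, where $T_p$ has $p+1$ letters $y$. The symmetry $x\leftrightarrow z$ shows that $T_\psi$ is even in $X$. With $D=\ad_b$, substitute
\[
X=\tfrac D2\coth(\tfrac D2)\,a=a+\tfrac1{12}[y,b]+\cdots,\qquad y=[a,b].
\]
Let $\xi^p_\psi$ be the polynomial of the part with $p+1$ letters $b$, divided by $\prod_{j=0}^p(-u_j)$. For diagonal $a$ we have $y_{jk}=(v_j-v_k)b_{jk}$, which gives (2). The component $\xi_i$ comes from $T_3$ and from the derivative of $T_1$ in the direction $\frac1{12}[y,b]$. This derivative is a divided difference, which gives (3).

The elements $x=\frac{D}{1-e^{-D}}a$ and $z=-\frac D{e^D-1}a$ are the moment maps of the left and right translations on $T^*\GL_N$, in exponential coordinates. The Kirillov-Kostant bracket of invariant functions is the same in the letters $(x,y)$ and $(x,z)$. So the substitution takes it, up to sign, to $\tr(\partial_aT\partial_bT'-\partial_aT'\partial_bT)$. Let $F,F'$ be the rational functions of $T,T'$, and express $\partial_a$ by divided differences. We obtain a cyclic sum in which $F'(v_0:\dots:v_j)F(v_j:\dots:v_p)$ occurs twice, with coefficients
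\[
\frac{v_p-v_j}{v_p-v_0}\qquad\text{and}\qquad\frac{v_j-v_0}{v_p-v_0}.
\]
The terms with $F$ and $F'$ exchanged have the opposite sign. The coefficients add up to one, which proves (1).

For (4), note that $X\cdot X=X-y/4$ and $X\cdot y=y\cdot X=y/2$. So the divergence is $(yy\to y)-\frac14(XX\to y)$ plus the operator which deletes one $X$. The latter kills our trees. Comparing terms linear in $y$, we see that the divergence of $T_{\sigma_i}$ is
\[
\tfrac1i\tr\big((X+y/2)^i-(X-y/2)^i-y^i\big).
\]
Now compare the terms cubic in $y$, as polynomials in $v_1,v_2,v_3$, and put $v_0=0$. Let $g_j$ be the second divided difference of $v\mapsto\epsilon_i(v-v_j)$ at the three points $v_k$ with $k\neq j$. The displayed expression gives $\frac14g_0-\delta_{i,3}$. The term $(XX\to y)T_1$ gives $g_1+g_2+g_3$, and $(yy\to y)T_3$ gives the left side of \eqref{circ} for $T_3$. The latter thus equals $\frac14\Sigma-\delta_{i,3}$, where
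\[
\Sigma=\sum_{j=0}^3g_j=\sum_{j\neq k}\frac{\epsilon_i(v_j-v_k)}{(v_l-v_k)(v_m-v_k)},\qquad\{j,k,l,m\}=\{0,1,2,3\}.
\]
On the other hand, put $r(a,b)=(b-a)/(ab(a+b))$. The coefficient of $\epsilon_i(u_0)$ in $R_i$ is $r(u_2,u_3)-r(u_1,u_2)$. The function $R_i$ is invariant under reversal, so \eqref{circ} sums it over the three quadrilaterals with vertices $v_0,\dots,v_3$. Each edge lies on two of them, and $r(a,b-a)+r(b,a-b)=3/(ab)$. Hence this sum is $-3\Sigma$, and (4) follows.
\end{proof}

For even $w$, let $\Pi_w$ be the space of antisymmetric polynomials
\[
\lambda(u,u')=\sum_{i+j=w}\lambda_{ij}\,\epsilon_i(u)\epsilon_j(u')\qquad(i,j\geq1\text{ odd})
\]
with $\sum_\cyc\lambda(u_1,u_2)=0$. This condition says that $\sum\lambda_{ij}\{\epsilon_i,\epsilon_j\}=0$. Put $\xi_1=0$. By Proposition \ref{prop:xi}, the element $\sum_{i,j\ge3}\lambda_{ij}\{\sigma_i,\sigma_j\}$ has depth at least four, and its depth four part is $\pm2\fc(\lambda)$, where
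\begin{equation}\label{cdef}
\fc(\lambda):=\sum\lambda_{ij}\{\xi_i,\epsilon_j\}\in\gr^4\grt .
\end{equation}

\section{Internally connected graphs}

\subsection{Definitions}
We use the complexes of \cite{SW}, with the conventions of \cite{F}, but we label the external vertices $0,\dots,n$. Thus $\graphs(n+1)$ is spanned by graphs without tadpoles whose internal vertices are at least trivalent and are connected to external ones. Edges are odd, so graphs with double edges vanish. A graph with $e$ edges and $v$ internal vertices has degree $2v-e$ and \emph{weight} $e-v$. The differential $d$ splits vertices. It preserves the weight, and each weight is finite-dimensional.

The internally connected graphs, with degree raised by one, form a complex $\sI(n)=\icg(n+1)$. We have $\graphs(n+1)=S(\sI(n)[1])$, which makes $\sI(n)$ an $L_\infty$-algebra. Its cohomology is $\mathfrak t_{n+1}$, with $t_{ij}$ the edge from $i$ to $j$ \cite{SW}.

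A \emph{hair} is an edge at the vertex $0$. We write $a_h$ for the part of $a$ with $h$ hairs, and call the nonzero part with the most hairs the \emph{top part}. Let $d_0$ be the part of $d$ which does not split the vertex $0$. It preserves the number of hairs, whereas $d-d_0$ lowers it. A graph in $\sI(0)$ of weight $w$ with $h$ hairs has $p=w+1-h$ internal loops, and $E_1^{p,1-p}(1)$ is the $p$-loop part of $H^1(\sI(0),d_0)$.

\begin{lemma}\label{lem:strict}
Let $C$ be a finite-dimensional complex with a grading by hairs and a differential $d$ as above, and assume that $H^{j-1}(C,d_0)=0$. If a $d$-coboundary $a$ of degree $j$ has at most $h$ hairs, then $a=db$ for some $b$ with at most $h$ hairs. In particular, $a_h$ is $d_0$-exact.
\end{lemma}
\begin{proof}
If a primitive $b$ has more than $h$ hairs, its top part is $d_0$-closed, hence equal to some $d_0c$. Replace $b$ by $b-dc$ and repeat.
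\end{proof}

\subsection{Cohomology with several external vertices}

\begin{lemma}\label{lem:free}
Let $n\geq1$, and let $\mathsf F\subset\sI(n)$ be spanned by the graphs in which the vertex $n$ is not isolated. Then $H(\mathsf F,d_0)$ is the free Lie algebra $L$ on the edges at $n$, placed in degree zero. The graphs which meet at least one of the vertices $1,\dots,n$ have $d_0$-cohomology $\bt_n$, where $x_i$ is the edge from $0$ to $i$.
\end{lemma}
\begin{proof}
The complex $\mathsf A=S^{\geq1}(\mathsf F[1])$ is spanned by the graphs all of whose internally connected components meet $n$. In weight $w\geq2$, write $\mathsf A=\mathsf A_1\oplus\mathsf A_{\geq2}$ according to the valence of $n$. The component $\mathsf A_{\geq2}\to\mathsf A_1$ of $d_0$ moves all edges at $n$ to a new internal vertex. It is bijective, and its inverse contracts the edge at $n$. So $\mathsf A$ is acyclic in weight $w$.

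The first claim is clear in weight one. Assume it in weights $<w$, and filter $\mathsf A/\mathsf F[1]$ by the number of factors. In weight $w$, the first page is $\bigwedge^{\geq2}L$ with the Chevalley-Eilenberg differential. As $L$ is free, the second page is $\bigwedge^2L/\partial\bigwedge^3L$, which the bracket identifies with $L$ in weight $w$. The connecting map to $H(\mathsf F,d_0)$ is given by the bracket, and it is bijective. This proves the first claim.

The relations of $\bt_n$ hold in cohomology, as top parts of those of $\mathfrak t_{n+1}$. They show that $\bt_n$ is the sum of the subalgebras generated by $x_j,t_{1j},\dots,t_{j-1,j}$. Decomposing graphs by their last non-isolated external vertex $j$ now gives the second claim.
\end{proof}

Fix a weight $w\geq2$. Let $\sN(n)\subset\sI(n)$ be the direct summand in which none of $1,\dots,n$ is isolated. By Lemma \ref{lem:free}, its $d_0$-cohomology lies in degree zero for $n\geq1$. It vanishes for $n=1$, and for $n=2$ it consists of the Lie polynomials $\phi(x_1,t_{12})$.

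Let $\Delta_i$ replace the vertex $i$ by two consecutive external vertices, and distribute its edges in all ways which leave neither of them isolated. Put
\[
\delta=\sum_{i=0}^n(-1)^i\Delta_i,\qquad\bar\delta=\sum_{i=1}^n(-1)^i\Delta_i .
\]
These are normalized cosimplicial differentials, which commute with $d$ and $d_0$ respectively. Let $\Tot=\bigoplus_{n\geq1}\sN(n)[-n]$, with differential $d_0\pm\bar\delta$. The sum is finite. Its cohomology is that of the complex $(H^0(\sN(\bullet),d_0),\bar\delta)$. Doubling a vertex acts on $\bt_n$ by the usual cabling, so $\bar\delta\phi(x_1,t_{12})=0$ is equation \eqref{LP}. Hence
\begin{equation}\label{tot1}
H^{\leq1}(\Tot)=0,\qquad H^2(\Tot)=\{\phi\text{ of weight }w\text{ satisfying \eqref{LP}}\}.
\end{equation}

Let $\sU(n)\subset\sN(n)$ consist of the $S_n$-antisymmetric combinations of graphs in which $1,\dots,n$ are univalent. It is stable under $d_0$ and is killed by $\bar\delta$.

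\begin{lemma}\label{lem:U}
The inclusion $\bigoplus_n\sU(n)[-n]\to\Tot$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Compute the cohomology of $\bar\delta$ first. Fix a graph with $l$ loose edges, which are to be attached to the vertices $1,\dots,n$. The ways of attaching them form the complex of ordered partitions of an $l$-element set. This is the chain complex of a permutohedron. Its cohomology is one-dimensional, and is represented by the antisymmetrized partition into singletons. Now take coinvariants under the automorphisms of the graph.
\end{proof}

If $\beta=d_0T\in\sU(n)$ has degree one, then its class in $H^{n+1}(\Tot)$ is represented by $\pm[\bar\delta T]\in H^0(\sN(n+1),d_0)$.

\subsection{Main theorem}
Let $q:\sI(0)\to\sU(1)$ move one hair, in all ways, to a new vertex $1$. Let $m$ merge the vertex $1$ into the vertex $0$. Both maps commute with $d_0$, and $mq=h$ on graphs with $h$ hairs. For a $d_0$-cocycle $\gamma\in\sI(0)$ of degree one, choose $T\in\sN(1)$ with $d_0T=q\gamma$, and define a Lie polynomial $\Psi[\gamma]$ by
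\[
\Psi[\gamma](x_1,t_{12})=[\Delta_1T].
\]

\begin{theorem}\label{thm:main}
We have $H^{\leq0}(\sI(0),d_0)=0$, and $\Psi:E_1^{p,1-p}(1)\to\lgrt^p$ is an isomorphism for every $p\geq1$.
\end{theorem}
\begin{proof}
The map $q$ is split injective. So \eqref{tot1} and Lemma \ref{lem:U} give the vanishing, and they show that $\Psi$ is well defined and injective, with values in the solutions of \eqref{LP}. If $\gamma$ has $h$ hairs, then $\Psi[\gamma]$ has $h-1$ letters $x$, hence $p$ letters $y$.

We have $H^2(\Tot)=H^1(\sU(1))\oplus H^0(\sU(2))$. Under the exchange of the vertices $1$ and $2$, classes from the first summand are symmetric, and classes from the second are antisymmetric. Since $x_1+x_2$ is central in $\bt_2$, this exchange sends $\phi(x,y)$ to $\phi(-x,y)$. Therefore $H^1(\sU(1))=\bigoplus_p\lgrt^p$ in weight $w$. It remains to show that every cocycle $\beta\in\sU(1)$ of degree one, say with $k$ hairs, is cohomologous to some $q\gamma$ with $d_0\gamma=0$.

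Define $q:\sN(1)\to\sN(2)$ as follows: rename the vertex $1$ as $2$, move one hair to a new vertex $1$, and subtract the same expression with $1$ and $2$ exchanged. Then $q\beta\in\sU(2)$, and
\[
(k+1)\beta=qm\beta+mq\beta .
\]
So it suffices to show that $q\beta$ is exact in $\sU(2)$.

Let $\pi$ be the projection of graphs of degree zero onto trivalent trees modulo the IHX relation \cite{SW}. We read these as trees in letters $x,y_1,\dots,y_n$, as in Section \ref{sec:trees}. The map $\pi$ kills coboundaries. It takes the bracket of $\bt_n$ to the Kirillov-Kostant bracket in the $y_i$, with $x$ as a parameter. It is injective on $H^0(\sN(n),d_0)$, because a Lie polynomial in the edges at $n$ is recovered from the part of its image which is linear in $y_n$.

Write $\beta=d_0T$, $S(x,y)=\pi T$ and $\phi(x_1,t_{12})=[\Delta_1T]$, and put $a=\partial_xS$. Then
\[
\pi\phi=S(x,y_1+y_2)-S(x,y_1)-S(x,y_2),\qquad\pi qT=\tr\big(y_1a(x,y_2)\big)-\tr\big(y_2a(x,y_1)\big).
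\]
The part of the first formula which is linear in $y_1$ gives $\phi=\partial_yS$. Invariance of $S$ then gives $[x,a]+[y,\phi]=0$, and hence
\[
\{t_{12},S(x,y_2)\}=\tr\big(y_1[x,a(x,y_2)]\big)=\{x_1,\tr(y_1a(x,y_2))\}.
\]
The same holds with $1$ and $2$ exchanged. Moreover $t_{12}$ commutes with $S(x,y_1+y_2)$, and $x_1+x_2$ commutes with all trees. We conclude that
\[
\{x_1,\pi qT\}=-\{t_{12},\pi\phi\}=\{x_1,\pi a(x_1,t_{12})\}.
\]
For diagonal $x$, the operator $\{x_1,-\}$ multiplies the coefficient of a cyclic monomial by $\pm\sum u_i$, summed over the positions of $y_1$. It is therefore injective on cyclic words which contain both $y_1$ and $y_2$. So $\pi(qT-Z)=0$ for a cocycle $Z\in\sN(2)$ representing $a(x_1,t_{12})$.

Now $q\beta=d_0(qT-Z)$, and the cocycle $\bar\delta(qT-Z)$ is killed by $\pi$, hence exact. Thus $q\beta$ is exact in $\Tot$, and by Lemma \ref{lem:U} also in $\sU(2)$.
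\end{proof}

\section{The valence filtration on M. Kontsevich's graph complex}

\subsection{Definitions}
The complex $\GC$ is spanned by connected graphs without tadpoles, with odd edges and at least trivalent vertices. A graph with $v$ vertices and $e$ edges has degree $2v-e-2$, and the differential splits vertices. The weight is the loop order. The subcomplex $\mf^p\GC$ is spanned by the graphs in which every valence is at most $v-p$, and $\mf^pH^0(\GC)$ is the image of $H^0(\mf^p\GC)$. In degree zero and weight $w$, the condition is that every valence is at most $w+1-p$.

Let $\mu:\GC\to\graphs(1)$ mark one vertex, in all ways, as the external vertex $0$. We use the following facts from \cite[Section 6]{W1}; see also \cite[Section 7]{RW} and \cite[Theorem 4.1]{AT}.
\begin{itemize}
\item The map $\mu$ is a chain map to the quotient $\mathsf G$ of $\graphs(1)$ by the graphs with at most one hair.
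\item Every class $c\in H^0(\GC)$ has a 1-vertex irreducible representative $\Gamma$. Then $\gamma=\mu\Gamma$ lies in $\sI(0)$, and $d\gamma$ consists of graphs with one hair.
\item Choose $T\in\sI(1)$ without isolated vertices such that $dT=\delta\gamma$. Then $\psi=\omega(c)$ is given by $\psi(t_{01},t_{12})=[\delta T]$, up to a nonzero normalizing factor which we suppress.
\end{itemize}

\subsection{Comparison with the depth filtration}

\begin{theorem}\label{thm:val}
Let $0\neq c\in H^0(\GC)$ have weight $w$, and let $\psi=\omega(c)$ have depth $p$. The least maximal valence of a cocycle representing $c$ is $h=w+1-p$. If a representative $\Gamma$ attains it, then $\Psi$ sends the class of the internally connected part of $(\mu\Gamma)_h$ to $-\bar\psi$.
\end{theorem}
\begin{proof}
\emph{The leading term.} Take $\gamma$ and $T$ as above. The class $[\delta T]$ does not depend on $T$, since $\sN(1)$ is acyclic. It does not change if we add to $\gamma$ a coboundary in $\sI(0)$ or graphs with one hair. As $\psi\neq0$, we may therefore assume that the top part $\gamma_h$ has $h\geq2$ hairs and is not $d_0$-exact. It is $d_0$-closed.

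The top part of $\delta\gamma$ is $q\gamma_h$. By Lemma \ref{lem:strict}, we may choose $T$ with at most $h-1$ hairs, so that $d_0T_{h-1}=q\gamma_h$. The top part of $\delta T$ is then $-\Delta_1T_{h-1}$. Its class $-\Psi[\gamma_h]$ is nonzero by Theorem \ref{thm:main}.

On the other hand, iterated brackets of edges give a cocycle for $\psi(t_{01},t_{12})$. Its top part has $w-p$ hairs and represents $\bar\psi(x_1,t_{12})\neq0$. Apply Lemma \ref{lem:strict} in $\sN(2)$ to the difference of the two cocycles. We obtain
\[
h-1=w-p,\qquad\Psi[\gamma_h]=-\bar\psi .
\]

\emph{The lower bound.} The complex $(\mathsf G,d_0)$ is a direct summand of the symmetric algebra of the complex $(\sI(0)[1],d_0)$. Hence $H^{-1}(\mathsf G,d_0)=0$ by Theorem \ref{thm:main}, and $\gamma_h$ is not $d_0$-exact in $\mathsf G$.

Let $\Gamma$ be any cocycle representing $c$, not necessarily 1-vertex irreducible, and let $h'$ be its maximal valence. The element $\mu\Gamma-\gamma$ is exact in $\mathsf G$, so Lemma \ref{lem:strict} applies to it. If $h'<h$, it shows that $\gamma_h$ is $d_0$-exact, which is false. If $h'=h$, it gives the last assertion of the theorem.

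\emph{Lowering the valence.} If $h'>h$, the lemma gives $(\mu\Gamma)_{h'}=d_0B$ for some $B$ of degree $-1$ with $h'$ hairs. Let $B'\in\GC$ be obtained from $B$ by forgetting the marking. Its graphs have $w$ vertices and $2w-1$ edges, so the sum of $(\text{valence}-3)$ over their vertices is $w-2$. Two vertices of valence at least $h'$ would force $2h'\leq w+4$. But Lemma \ref{lem:half} gives
\[
2h'\geq2(w+2-p)\geq w+5 .
\]
So all unmarked vertices of $B$ have valence less than $h'$. Consequently, $\Gamma-dB'$ has maximal valence at most $h'$, and $\mu(\Gamma-dB')_{h'}=0$. Marking a vertex of valence $h'$ and then forgetting the marking multiplies a graph by the number of such vertices. Thus $\Gamma-dB'$ has no vertex of valence $h'$. We repeat this until $h'=h$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
The first assertion of Theorem \ref{thm:val} is Theorem A. The second shows that $\gr^p\grt\subset\lgrt^p$, and identifies this inclusion with the marking map. The rest of Theorem B is Theorem \ref{thm:main} and Proposition \ref{prop:ls}.
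\end{proof}

\section{Depth four}

We now know that $\gr^4\grt\subset\lgrt^4\subset\ls^4\subset\fk^4$, and we show that the outer terms agree. They vanish in odd weight. Fix an even weight $w\geq4$, put $k=w-4$, and let $S_w$ be the space of cusp forms of weight $w$ for $\SL_2(\Z)$.

\subsection{A resolution of the Steinberg module}
Let $V$ be a lattice of rank $m$. Let $\cP(V)$ be spanned by symbols $\langle u_1,\dots,u_m\rangle$, one for each basis, and put $u_0=-\sum u_i$. We impose invariance under $u\mapsto-u$, cyclic invariance in $u_0,\dots,u_m$, and alternality in $u_1,\dots,u_m$. For $m\geq2$, write $r\in\cP(V)$ for any of the sums of symbols on the left of \eqref{circ}. Let $\cD(V)$ be the quotient by these elements. For $m\leq2$, we have $\cD=\cP$.

Let $(\bigwedge^j\cP)(V)$ be spanned by the products $a_1\wedge\dots\wedge a_j$, where $a_i\in\cP(V_i)$ and $V=\bigoplus V_i$. Define $\bigwedge^j\cD$ in the same way. Consider the odd derivation given by
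\[
\partial\langle u_1,\dots,u_m\rangle=\sum_\cyc\sum_{j=1}^{m-1}\langle u_1,\dots,u_j\rangle\wedge\langle u_{j+1},\dots,u_m\rangle .
\]
This is a variant of A. Goncharov's modular complex. The next proposition, and the map $c$ in its proof, follow \cite{G1,G3}. We include a proof because we impose only the relations \eqref{circ}, and because we need exactness at the level of modules.

\begin{proposition}\label{prop:res}
Let $m=4$ and $M_j=(\bigwedge^{4-j}\cD)(V)$. Let $\St$ be the Steinberg module of $V\otimes\Q$. Then $\partial$ induces an exact sequence
\[
0\to M_3\to M_2\to M_1\to M_0\to\St\to0 .
\]
\end{proposition}
\begin{proof}
We use the Voronoi complex $\Vor(V)$ for $m\leq4$, graded by the dimension of the cones \cite{LS,EGS}. A cell is given by a finite set of vectors $\pm u$ which span $V\otimes\Q$, and faces which do not span are set to zero. The homology of $\Vor(V)$ is the Steinberg module, in degree $m$. By the classical list of cells in rank $\leq4$, the cells of dimension $\leq8$ are the faces of cones of type $A_m$. They are thus given by the connected simple graphs on an affine basis $v_0,\dots,v_m$ of $V$, with a vector $v_i-v_j$ for each edge, and the boundary deletes edges. Under direct sum, $\Vor$ is the free graded commutative algebra on the indecomposable cells. Let $\overline{\Vor}$ be its quotient by the decomposable ones. In dimension $\leq8$, this is spanned by the single edge and the 2-connected graphs.

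Write oriented simplicial cells as exterior products of vectors $[u]=[-u]$. Put $c\langle u\rangle=[u]$ and
\[
c\langle u_1,\dots,u_m\rangle=[u_0]\wedge\sum_{j=1}^{m-1}c\langle u_1,\dots,u_j\rangle\wedge c\langle u_{j+1},\dots,u_m\rangle .
\]
This is the sum over the triangulations of the polygon with sides $u_0,\dots,u_m$, and it has odd degree $2m-1$. It is cyclically invariant, since rerooting the dual tree moves each edge past an even number of edges. By induction, it is alternal and the terms of its boundary which delete a diagonal cancel. Deleting the sides gives $\partial c=c\partial$.

We claim that the homology of $\overline{\Vor}(V)$ vanishes below degree $2m-1$, that $c$ identifies it with $\cD(V)$ in degree $2m-1$, and that there is no other homology if $m\leq3$. This is clear for $m\le2$.

For $m=3,4$, the dissections of polygons span a subcomplex. Such a cell has a unique circuit $\pm\{u_0,\dots,u_m\}$ of full length. For a fixed circuit we get the augmented chain complex of the space of trees with $m+1$ leaves. This space consists of three points if $m=3$, and is the Petersen graph if $m=4$. Its reduced homology lies in the top degree, has dimension $(m-1)!$, and is spanned by the cycles $c$. Each circuit contributes at most $(m-1)!$ dimensions to $\cP(V)$. So the subcomplex has homology $\cP(V)$.

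If $m=3$, the only other cells are the complete graphs $K_4$. The boundary of such a cell is a sum of terms $\pm c$ over its three Hamiltonian cycles. The signs agree, because a rotation of order three permutes the edges evenly. So the boundary is $\pm c(r)$. The boundary map is injective on these cells, since $\Vor(V)$ is exact in degree six.

If $m=4$, there are five other types of dimension $\leq8$:
\begin{itemize}
\item $K_{2,3}$ and $K_{1,1,3}$;
\item the graph $S$ obtained by subdividing an edge of $K_4$, and the graph $S'$ obtained from $S$ by restoring that edge;
\item the wheel with four spokes.
\end{itemize}
The face relation matches the cells $K_{2,3}$ bijectively with the cells $K_{1,1,3}$, and the cells $S$ with the cells $S'$. We cancel these pairs. A wheel has four faces of type $S$. After we correct it by the four matching cells $S'$, its boundary consists of twenty triangulated pentagons, five for each of its four Hamiltonian cycles. The terms $K_{1,1,3}$ cancel because the result is a cycle. A rotation of the wheel permutes the edges evenly, so this boundary is again $\pm c(r)$. This proves the claim.

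Finally let $m=4$, and filter $\Vor(V)$ by the number $j$ of indecomposable factors. For $j\geq2$, the first page is $M_{4-j}$, in degree $8-j$. For $j=1$, it is $M_3$ in degree $7$, together with possible terms of higher degree. The first differential on $M_\bullet$ is $\partial$, and all other differentials vanish for degree reasons. Since $\Vor(V)$ resolves $\St$, the proposition follows.
\end{proof}

\subsection{The upper bound}
From now on, $V=\Z^4$, $G=\GL(V)$ and $O=\Sym(V\otimes\Q)$. All $\Hom$ and $\Ext$ groups are taken over $\Q[G]$. The complex $\Hom(M_\bullet,O_k)$ is the part of depth four and weight $w$ of the Chevalley-Eilenberg chain complex of $\fk$. We use two known results.
\begin{itemize}
\item Borel-Serre duality \cite{BS} (see \cite{PS} for the twist). For every $\Q[G]$-module $B$,
\begin{equation}\label{dual}
\Ext^i(\St,B)\cong H_{6-i}(G;B\otimes\det),
\end{equation}
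naturally in $B$ and compatibly with connecting maps. The same holds for $\GL_2(\Z)$, with $1$ in place of $6$.
\item I. Horozov's theorem \cite[Theorem 1.1]{H}. The group $H_j(G;O_k\otimes\det)$ vanishes for $j\neq3$, and has dimension $1+\dim S_w$ for $j=3$. It is stated there for cohomology; dualize and apply the automorphism $g\mapsto{}^tg^{-1}$.
\end{itemize}

The modules $M_0$, $M_1$ and $\widetilde M_2=(\bigwedge^2\cP)(V)$ are induced from finite subgroups, hence projective. With $Y=\ker(\widetilde M_2\to M_1)$, we therefore have
\[
\Ext^3(\St,B)=\operatorname{coker}\big(\Hom(\widetilde M_2,B)\to\Hom(Y,B)\big).
\]
Let $Y_0=\ker(\widetilde M_2\to M_2)$, which is spanned by the elements $r\wedge\langle u\rangle$. By Proposition \ref{prop:res}, $Y=\partial\cP(V)+Y_0$ and $Y/Y_0\cong\cD(V)$. So an element of $\fk^4$ is a map on $Y$ which vanishes on $Y_0$. It extends to $\widetilde M_2$ exactly when it is a sum of brackets. We obtain an injection
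\[
\iota:(\fk/[\fk,\fk])^4_w\hookrightarrow\Ext^3(\St,O_k).
\]

\begin{lemma}\label{lem:upper}
Let $L$ run over the lines in $V\otimes\Q$. There is a $G$-map $\nu:Y\to\bigoplus_LL^{k}$ with $\nu(\partial\cP(V))=0$ and $\nu(r\wedge\langle u\rangle)=u^k$. Its class $[\nu]\in\Ext^3(\St,O_k)$ is not in the image of $\iota$. Hence $\dim(\fk/[\fk,\fk])^4_w\leq\dim S_w$.
\end{lemma}
\begin{proof}
Map $\widetilde M_2$ to $\bigoplus_LL^k\otimes\operatorname{Frac}\Sym(V_\Q/L)$ by
\[
\langle u_1,u_2,u_3\rangle\wedge\langle u\rangle\mapsto-u^k\otimes\xi_3(u_1,u_2,u_3),\qquad L=\Q u,
\]
and by zero on products of two symbols of rank two. On $\partial\langle u_1,\dots,u_4\rangle$, the component at $L=\Q u_4$ is a multiple of $\xi_3(u_1,u_2,u_3)-\xi_3(u_0,u_1,u_2)$. This vanishes modulo $u_4$ by cyclic invariance, and the other components vanish in the same way. By Proposition \ref{prop:xi}(4), the element $r\wedge\langle u\rangle$ is sent to $u^k\otimes1$. The restriction to $Y$ is $\nu$.

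If $[\nu]$ were in the image of $\iota$, some $G$-map $\widetilde M_2\to O_k$ would send each $r\wedge\langle u\rangle$ to $u^k$. Fix $V=V_3\oplus\Z u$ and take the coefficient of $u^k$. We get a $\GL(V_3)$-invariant functional on $\cP(V_3)$ which is $1$ on $r$. But an invariant functional is constant on symbols, so it is zero by alternality. The last assertion now follows from I. Horozov's theorem.
\end{proof}

\subsection{The elements $\fc(\lambda)$ as connecting classes}
A \emph{triangle} is a set $t=\{\pm a,\pm b,\pm(a+b)\}$, where $(a,b)$ is part of a basis of $V$. Let $W_t$ be its span. Let $A$ be the $O$-module generated by symbols $[a,b]$ subject to
\[
[a,b]=-[b,a]=[b,-a-b]=[-a,-b].
\]
It is free, with one generator for each triangle. Let $J\subset A$ be the submodule generated by the spaces $W_t[a,b]$. Let $K\subset\operatorname{Frac}(O)\oplus J$ be the $O$-submodule generated by $(1,0)$ and the elements
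\[
\kappa(a,b)=\Big(\frac1a-\frac1b,\ (a+b)[a,b]\Big).
\]
If $a+b+c=0$, then
\[
\kappa(a,b)+\kappa(b,c)+\kappa(c,a)=0,\qquad b\,\kappa(b,c)-a\,\kappa(c,a)=(3,0).
\]
These are the relations of a Koszul resolution. Hence the sequence
\begin{equation}\label{ext}
0\to O\to K\to A\to A/J\to0
\end{equation}
is exact. For each $t$, it receives a map from the Koszul resolution of $\Sym(V_\Q/W_t)\otimes\det W_t$, which is equivariant for the stabilizer of $t$ and is multiplication by $\pm3$ on $O$. Let
\[
\partial_K:\Ext^1(\St,(A/J)_{k+2})\to\Ext^3(\St,O_k)
\]
be the connecting map of \eqref{ext}.

\begin{proposition}\label{prop:conn}
The image of $\partial_K$ consists of the classes $\iota\fc(\lambda)-\lambda_{3,w-3}[\nu]$ with $\lambda\in\Pi_w$.
\end{proposition}
\begin{proof}
For $\lambda\in\Pi_w$, define $\alpha_\lambda:M_1\to A$ by
\[
\langle a,b\rangle\wedge\langle u\rangle\wedge\langle u'\rangle\mapsto\lambda(u,u')[a,b].
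\]
Since $\sum_\cyc\lambda=0$, the map $\alpha_\lambda\partial$ vanishes on products of two symbols of rank two. Let $\beta_\lambda$ also vanish on these, and put
\[
\beta_\lambda\big(\langle u_1,u_2,u_3\rangle\wedge\langle u\rangle\big)=\sum\lambda_{ij}\,\epsilon_j(u)\Big(12\,\xi_i(u_1,u_2,u_3),\ \sum_\cyc\big(\epsilon_i(u_3)-\epsilon_i(u_0)\big)[u_1,u_2]\Big).
\]
The polynomial $\epsilon_i(u_3)-\epsilon_i(u_0)$ is divisible by $u_1+u_2$. So Proposition \ref{prop:xi}(3) shows that $\beta_\lambda$ maps $\widetilde M_2$ to $K$. Its second component is $\alpha_\lambda\partial$. Thus $\alpha_\lambda$ is a cocycle modulo $J$, and $\partial_K[\alpha_\lambda]$ is the class of $\beta_\lambda|_Y:Y\to O_k$. On $\partial\cP(V)$, this map is $12\,\fc(\lambda)$ by \eqref{cdef}. On $r\wedge\langle u\rangle$, it is $-12\lambda_{3,w-3}u^k$ by Proposition \ref{prop:xi}(4). Hence
\[
\partial_K[\alpha_\lambda]=12\big(\iota\fc(\lambda)-\lambda_{3,w-3}[\nu]\big).
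\]

It remains to show that $\lambda\mapsto[\alpha_\lambda]$ is bijective. Write $V=W\oplus V'$ with $W=\Z e_1+\Z e_2$ and $V'=\Z e_3+\Z e_4$. Suppose that $\alpha_\lambda\equiv\alpha_0\partial\bmod J$. Map $A/J$ to $\Sym(V_\Q/W)\otimes\det W$, by $[a,b]\mapsto a\wedge b$ for triangles in $W$ and by zero for the others. For a basis $a,b$ of $W$, the reflection $a\mapsto-a$ fixes $\langle a\rangle\wedge\langle b\rangle\wedge\langle e_3\rangle\wedge\langle e_4\rangle$ and acts by $-1$ on this target. So the image of $\alpha_0$ vanishes on such products. Evaluating on $\langle e_1,e_2\rangle\wedge\langle e_3\rangle\wedge\langle e_4\rangle$, we get $\lambda=0$.

The group $G$ acts transitively on triangles. The stabilizer of a triangle in $W$ is $H=(D\times\GL(V'))\ltimes N$, where $D$ is finite and $N=\Hom_\Z(V',W)\cong\Z^4$. It acts trivially on $H_4(N)$, and $\GL_2(\Z)$ is virtually free. By \eqref{dual} and Shapiro's lemma,
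\[
\Ext^1(\St,(A/J)_{k+2})=H_5(H;\Sym^{k+2}V'_\Q\otimes\det V')=H_1(\GL(V');\Sym^{k+2}V'_\Q\otimes\det V').
\]
By duality in rank two, this is the space of equivariant maps from the Steinberg module of $V'$ to $\Sym^{k+2}V'_\Q$. The resolution $\Vor(V')$ identifies that space with $\Pi_w$. So the dimensions agree.
\end{proof}

\subsection{An Eisenstein cocycle}
Assume that $w\geq12$. We use a differential form version of R. Sczech's cocycle \cite{Sc}; compare \cite{BCG}. Let $Q$ run over the positive definite forms on $V_\R$, extended bilinearly to $V_\C$. For $0\neq z\in V_\C$, put $\zeta=Q(\cdot,\bar z)\in V_\C^*$ and
\[
\varphi_z(P)=\frac{P(\zeta)\,\det(\zeta,d\zeta,d\zeta,d\zeta)}{\zeta(z)^w},\qquad P\in O_k .
\]
This is the pullback of a holomorphic form of top degree on an open subset of $\mathbb P^3$, so it is closed. It is equivariant under $\SL(V_\R)$. For $\det Q=1$, its norm in the metrics defined by $Q$ is at most a constant times $Q(z,\bar z)^{-w/2}$. For $\tau$ in the upper half plane, put
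\[
E_\tau=\sum\varphi_{a\tau+b},
\]
summed over the linearly independent pairs $a,b\in V$. As $w>8$, the sum of the norms converges and has moderate growth. So $E_\tau$ is a closed $G$-invariant $3$-form with values in $(O_k\otimes\det)^*\otimes\C$. By \eqref{dual}, it defines a linear map $\Theta$ from $\Ext^3(\St,O_k)\otimes\C$ to functions of $\tau$.

We evaluate $\Theta$ by the standard description of the homology of parabolic subgroups \cite[\S2]{Schw}. Let $V=W\oplus V'$, $N=\Hom_\Z(V',W)$ and $\fn=N\otimes\Q$, and let $G'\subset\GL(W)\times\GL(V')$. For an algebraic representation $B$ of the stabilizer of $W$,
\[
H_*(G'\ltimes N;B)=\bigoplus_{a,b} H_a(G';H_b(\fn;B)).
\]
This is natural in $B$ and compatible with connecting maps. A closed invariant form is evaluated on a summand by averaging it over $N_\R/N$ and contracting it with Chevalley-Eilenberg cycles. We use the coordinates $Q(v''+v')=|v''+nv'|^2+Q'(v')$, where $v''\in W_\R$, $v'\in V'_\R$ and $n\in N_\R$. For $z=z''+z'$, we put $s=z''+nz'$. By the rank of $z'=a'\tau+b'$ we mean the rank of the pair $(a',b')$.

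\begin{lemma}\label{lem:nu}
We have $\Theta[\nu]=0$.
\end{lemma}
\begin{proof}
Take $W=\Z e_1$ and $L=\Q e_1$. By Shapiro's lemma, $[\nu]$ comes from the homology of the stabilizer of $W$ with coefficients in $L^k\otimes\det$. Put $n_j=e_1\partial/\partial e_j$ for $j=2,3,4$. For $j\notin I$, the cycle $n_I\otimes e_1^k$ is, up to sign, the boundary of $n_j\wedge n_I\otimes e_je_1^{k-1}$. So $H_b(\fn;L^k)\to H_b(\fn;O_k)$ is zero for $b\leq2$. It therefore suffices to show that $E_\tau(e_1^k)$ has integral zero over the torus $N_\R/N$.

Let $Q'$ be the standard form. On $N_\R$, the form $\varphi_z(e_1^k)$ is a constant times
\[
\frac{\bar s^{\,w-2}\,(\bar s^2-\bar z'\cdot\bar z')}{(|s|^2+|z'|^2)^w}\,d^3n .
\]
Here $z'\neq0$. Unfolding along an $N$-orbit gives the integral of this function of $s$ over $z''+N_\R z'$. If $z'$ has rank two, this domain is $\C$, and the integral vanishes by rotation. Otherwise, we rescale $z$ so that $z'$ is real. The domain is then a horizontal line. Along it, the integrand is a constant times the derivative of $\big(\bar s/(|s|^2+|z'|^2)\big)^{w-1}$, which vanishes at both ends.
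\end{proof}

\begin{proposition}\label{prop:L}
The image of $\Theta\partial_K$ contains $S_w$.
\end{proposition}
\begin{proof}
Take $W=\Z e_1+\Z e_2$, $V'=\Z e_3+\Z e_4$ and $G'=\SL(V')$, so that $G'\ltimes N\subset H$. Below, $\sim$ denotes equality up to a nonzero constant which depends only on $w$.

\emph{The connecting map.} Let $\ell,\ell'$ be a basis of $V'_\C$ of determinant one. For $i=1,2$, put $m_i=e_i\partial/\partial\ell$ and $n_i=e_i\partial/\partial\ell'$. The $n_i$ kill all polynomials in $e_1,e_2,\ell$. In the Koszul resolution of $\Sym V'_\C$, the boundary of $m_1\wedge m_2\otimes\ell^{k+2}$ lifts to $(k+2)\ell^{k+1}(m_2\otimes e_1-m_1\otimes e_2)$, with coefficients in $O\otimes W$. The boundary of this lift is $\pm(k+2)(k+1)\ell^k$ times the Koszul relation. So the connecting map $H_4(\fn;\Sym^{k+2}V'_\Q)\to H_2(\fn;O_k)$ is, up to a nonzero constant,
\[
\ell^{k+2}\mapsto n_1\wedge n_2\otimes\ell^k .
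\]
Hence, on $H_1(G';\Sym^{k+2}V'_\C)$, the map $\Theta\partial_K$ is given up to a nonzero constant by a closed $1$-form $\theta$ on the hyperbolic plane $\{\det Q'=1\}$. Namely, $\theta(\ell^{k+2})$ is the average of $E_\tau$, contracted with $n_1\wedge n_2\otimes\ell^k$.

\emph{The average.} Put $\eta=Q'(\cdot,\bar z')$ and $\ell^\vee=\det(\ell,\cdot)$. By equivariance, we may compute at $n=0$, with $z$ replaced by $s+z'$. There $\zeta=(\bar s,\eta)$, and its derivative along $n_i$ is $(\ell^\vee(\bar z')e_i,\ \bar s_i\ell^\vee)$. So the contraction of $\varphi_z$ is
\[
\sim\ \eta(\ell)^k\,\frac{\ell^\vee(\bar z')^2\det(\eta,d\eta)-\ell^\vee(\bar z')\,(\bar s_1^2+\bar s_2^2)\det(\ell^\vee,d\eta)}{(|s|^2+\eta(z'))^w}.
\]
This vanishes for $z'=0$. If $z'$ has rank two, summing over $z''$ and averaging over $n$ amounts to $(\operatorname{Im}\tau)^{-2}$ times the integral over $s\in\C^2$. The second term drops out by rotation, and we obtain $\sim(\operatorname{Im}\tau)^{-2}\theta_{z'}$, where
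\[
\theta_{z'}(\ell^{k+2})=\det(\ell,\bar z')^2\,\frac{\eta(\ell)^k\det(\eta,d\eta)}{\eta(z')^{k+2}} .
\]
The terms with $z'$ of rank one are grouped by rational lines in $V'$. Each group is invariant under the real unipotent subgroup which fixes its line.

\emph{Pairing with a cusp form.} Regard $f\in S_w$ as a $G'$-invariant function of degree $-w$ on the cone of vectors $\ell=\ell_3e_3+\ell_4e_4$ with $\operatorname{Im}(\ell_3/\ell_4)>0$. Identify $Q'$ with its isotropic line $\C\ell$ in this cone. The Eichler-Shimura form
\[
\varpi_f=f(\ell)\,\ell^{k+2}\det(\ell,d\ell)
\]
is closed and rapidly decreasing. By Poincar\'e duality, it defines a class $[f]\in H_1(G';\Sym^{k+2}V'_\C)$, on which $\theta$ takes the value $\int\theta\wedge\varpi_f$. The bound on the norms allows us to unfold this integral. The terms of rank one contribute zero, because $f$ has no constant term. The other terms give the integrals of $\theta_{z'}\wedge\varpi_f$ over the whole plane, for $z'$ modulo $G'$.

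Suppose that $z'=e$ lies in the cone, and parametrize the plane by $\ell=e+\varrho\bar e$ with $|\varrho|<1$. After rescaling $\eta$, which does not change $\theta_{z'}$, we have
\[
\eta(e)=1,\qquad\eta(\bar e)=\frac{-2\bar\varrho}{1+|\varrho|^2},\qquad\eta(\ell)=\frac{1-|\varrho|^2}{1+|\varrho|^2}.
\]
Therefore
\[
\theta_e\wedge\varpi_f\sim\det(e,\bar e)^2\,f(e+\varrho\bar e)\,\frac{(1-|\varrho|^2)^k}{(1+|\varrho|^2)^{k+2}}\,d\varrho\wedge d\bar\varrho .
\]
By the mean value property, the integral is $\sim\det(e,\bar e)^2f(e)$. For $z'=\bar e$, the same computation gives an additional factor $\pm\varrho^w$, and the integral is zero.

The vectors $z'$ in the cone are $(a\tau+b)e_3+(c\tau+d)e_4$ with $j=ad-bc>0$, and $\det(z',\bar z')^2=-4j^2(\operatorname{Im}\tau)^2$. In terms of the Hecke operators $T_j$, we obtain
\[
\Theta\partial_K[f]\sim\sum_{j\geq1}j^{3-w}\,T_jf .
\]
For an eigenform, this is $L(f,w-3)\,f$. Since $w-3>w/2+1$, the Euler product converges absolutely, so $L(f,w-3)\neq0$. The eigenforms span $S_w$.
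\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem C]
We claim that the elements $\fc(\lambda)$ span $(\fk/[\fk,\fk])^4_w$, and that this space has dimension $\dim S_w$. For $w<12$, it is zero by Lemma \ref{lem:upper}. For $w\geq12$, Proposition \ref{prop:conn} and Lemma \ref{lem:nu} show that $\Theta\iota\fc$ has the same image as $\Theta\partial_K$. By Proposition \ref{prop:L}, the map $\iota\fc$ thus has rank at least $\dim S_w$. Lemma \ref{lem:upper} gives the opposite inequality and proves the claim.

By Theorem \ref{thm:known} and Proposition \ref{prop:xi}, the depth four part of $[\fk,\fk]$ lies in $\gr^4\grt$. So do the $\fc(\lambda)$, by \eqref{cdef}. Hence $\fk^4=\gr^4\grt$. Together with Theorems A, B and \ref{thm:known}, this gives \eqref{conj} for $p\leq4$.
\end{proof}

\begin{corollary}\label{cor:BK}
Let $\mathfrak g\subset\grt$ be any graded subalgebra which contains a choice of the $\sigma_i$, for instance the motivic Lie algebra. Then $\gr^p\mathfrak g=\ls^p$ for $p\leq4$. With $s$ counting weight and $t$ counting depth, the enveloping algebra of $\gr\mathfrak g$ has Hilbert series
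\[
\frac1{1-\mathbb O\,t+\mathbb S\,t^2-\mathbb S\,t^4}\mod t^5,\qquad\mathbb O=\frac{s^3}{1-s^2},\quad\mathbb S=\frac{s^{12}}{(1-s^4)(1-s^6)} .
\]
\end{corollary}
\begin{proof}
All elements of $\grt$ used in the proof of Theorem C lie in $\mathfrak g$. Let $\chi$ be the inverse of the Hilbert series. By A. Goncharov's dimension formulas in depth $\le 3$ \cite{G2}, we have $\chi\equiv1-\mathbb Ot+\mathbb St^2\bmod t^4$. Modulo $t^5$, the series $(1-st)\chi$ is the Euler characteristic of the Chevalley-Eilenberg complex of $\fk$, and it has the same coefficient of $t^4$ as $\chi$.

The cohomology of $\Hom(M_\bullet,O_k)$ at $M_0,M_1,M_2$ is $\Ext^i(\St,O_k)$ for $i=0,1,2$, which vanishes by I. Horozov's theorem. At $M_3$, it has dimension $\dim S_w$. So the coefficient of $t^4$ is $-\sum_w(\dim S_w)s^w=-\mathbb S$.
\end{proof}

\end{document}
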